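\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newcommand{\bE}{\mathbb{E}}
\newcommand{\bF}{\mathbb{F}}
\newcommand{\bS}{\mathbb{S}}
\newcommand{\bT}{\mathbb{T}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\BP}{\mathrm{BP}}
\newcommand{\BPn}[1]{\mathrm{BP}\langle #1\rangle}
\newcommand{\MU}{\mathrm{MU}}
\newcommand{\ko}{\mathrm{ko}}
\newcommand{\ku}{\mathrm{ku}}
\newcommand{\KO}{\mathrm{KO}}
\newcommand{\KU}{\mathrm{KU}}
\newcommand{\tmf}{\mathrm{tmf}}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\mot}{\mathrm{mot}}
\newcommand{\olS}{\overline{\bS}}
\newcommand{\olB}{\overline{B}}
\newcommand{\olH}{\overline{H}}
\newcommand{\wtl}{\widetilde}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\fil}{fil}
\DeclareMathOperator{\gr}{gr}
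\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\K}{K}
\DeclareMathOperator{\map}{map}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\TC}{TC}
\DeclareM\textbf{}athOperator{\TP}{TP}
\DeclareMathOperator{\wt}{wt}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{construction}[theorem]{Construction}
\newtheorem{notation}[theorem]{Notation}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\numberwithin{table}{section}

\begin{document}

\title[Finite resolutions of algebraic $K$-theory]
{Finite resolutions of algebraic $K$-theory \\ by truncated Brown--Peterson spectra}
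\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove, at every prime and every height, that the topological cyclic
homology of $\BPn{n}$ has a finite resolution by suspensions of
$\BPn{n+1}$, with one copy for each basis element in its syntomic
cohomology modulo $(p,v_1,\dots,v_{n+1})$. At the prime~$2$, the spectrum
$C\eta\otimes\TC(\ko)$ is built from $14$ copies of $\tmf_1(3)$, and
$\K(\ko)$ lies in the thick subcategory generated by~$\tmf$. These results
follow from a characterization, in terms of motivic filtrations, of the
spectra that can be built from finitely many copies of $\BPn{m}$. They
confirm the Hahn--Wilson conjecture for the basic examples of chromatic
redshift.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

The motivic filtration of Hahn--Raksit--Wilson~\cite{HRW} has led to
calculations of the syntomic cohomology, with finite coefficients, of
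connective real $K$-theory~\cite{AKAR}, of Morava $K$-theory~\cite{AKHW}
and of the truncated Brown--Peterson spectra~\cite{AK26}. Such calculations
give information about homotopy groups, but do not say what kind of
spectrum topological cyclic homology is. In this paper we recover that
spectrum from the same data, up to finitely many attaching maps. All
spectra are completed at a prime~$p$.

Our model is the description of $\TC(\bZ)$ by
B\"okstedt--Madsen~\cite{BM94} and, for $p=2$, by Rognes~\cite{Rog99}, as a
spectrum assembled from finitely many copies of connective topological
$K$-theory. One height up, for the Adams summand $\ell=\BPn{1}$ and
$p\ge5$, Ausoni--Rognes~\cite{AR02} found that $V(1)_*\TC(\ell)$ is free of
rank $4p+4$ over $V(1)_*\BPn{2}=\bF_p[v_2]$. This led to the redshift
conjectures~\cite{AR08}, and to the proposal that $\K(\ku)$ is a form of
elliptic cohomology~\cite{BDR04}. Hahn--Wilson~\cite{HW22} then proved that
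$\TC(\BPn{n})$ has fp-type $n+1$ in the sense of~\cite{MR99}.

The Hahn--Wilson conjecture, recorded in~\cite{LP}, predicts that every
spectrum of fp-type at most~$m$ lies in the thick subcategory generated by
$\BPn{m}$. Lee--Pstr\k{a}gowski~\cite{LP} proved it for $m=1$, and proved a
$K(m)$-local analogue for all~$m$. We understand that a counterexample for
$m=2$ and large primes has recently been announced by OpenAI; nothing below
depends on this. We show that the prediction is correct for algebraic
$K$-theory, in a precise form.

By a \emph{resolution} of~$X$ with \emph{layers} $F^c,\dots,F^d$ we mean a
sequence of maps
\[
0=X_{d+1}\to X_d\to\dots\to X_c=X
\qquad\text{with}\qquad X_s/X_{s+1}\simeq F^s\,.
\]
We say that $X$ is \emph{finitely built} from~$B$ if it has a resolution
whose layers are finite sums of suspensions and desuspensions of~$B$.
Retracts are not allowed.

\begin{thmx}[Theorem~\ref{thm:BPn}]\label{thm:A}
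Let $p$ be any prime, let $n\ge0$, and let $R$ be an $\bE_1$ $\MU$-algebra
form of $\BPn{n}$. Then $\TC(R)$ has a resolution with layers
\[
F^s=\bigoplus_x\Sigma^{|x|}\BPn{n+1}\,,\qquad 0\le s\le n+2\,,
\]
where $x$ runs through a basis for the syntomic cohomology modulo
$(p,v_1,\dots,v_{n+1})$ of~$R$ in motivic filtration~$s$, and $|x|$ is the
stem of~$x$. There are $2^{n+2}+2^n(n+1)(p-1)$ summands in all. The
spectrum $\K(R^\wedge_p)$ is also finitely built from $\BPn{n+1}$.
\end{thmx}

Thus each of the $4p+4$ generators found by Ausoni--Rognes accounts for an
actual copy of $\BPn{2}$ in $\TC(\ell)$. Applying the same method to the
calculation of Angelini-Knoll--Ausoni--Rognes, we obtain the following.

\begin{thmx}[Theorem~\ref{thm:ko}]\label{thm:B}
Let $p=2$. The spectrum $C\eta\otimes\TC(\ko)$ has a resolution by $14$
suspensions of $\tmf_1(3)$, arranged in four layers as in
Table~\ref{tab:ko}. The spectra $\TC(\ko)$, $\K(\ko)$, $\K(\KO)$, $\K(\ku)$
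and $\K(\KU)$ all lie in the thick subcategory generated by~$\tmf$.
\end{thmx}

\begin{table}[ht]
\begin{tabular}{cl}
\hline
layer & degrees $k$ of the summands $\Sigma^k\tmf_1(3)$\\
\hline
$F^0$ & $0$\\
$F^1$ & $-1,\ 1,\ 3,\ 5,\ 5,\ 7$\\
$F^2$ & $4,\ 6,\ 6,\ 8,\ 10,\ 12$\\
$F^3$ & $11$\\
\hline
\end{tabular}
\medskip
\caption{The resolution of $C\eta\otimes\TC(\ko)$}\label{tab:ko}
\end{table}

Projecting to the layer $F^0$, we get in Corollary~\ref{cor:unital} unital
maps of spectra
\[
\K(\BPn{n})\longrightarrow\BPn{n+1}
\qquad\text{and}\qquad
\K(\ko)\longrightarrow\tmf_1(3)\,.
\]
By~\cite[\S7]{AKAR}, one cannot replace $\tmf_1(3)$ by $\tmf$ here. We do
not claim that these maps are multiplicative, and we do not determine the
attaching maps in our resolutions.

The bound on the fp-type, the Lichtenbaum--Quillen property and the
telescope conjecture all pass from $\BPn{n+1}$ to the thick subcategory
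that it generates. So Theorems~\ref{thm:A} and~\ref{thm:B} are a common
strengthening of those results in \cite{HW22,HRW,AKAR,AK26}. They are
instances of a general criterion. See Section~\ref{sec:motivic} for the
notation.

\begin{thmx}[Theorems~\ref{thm:narrow} and~\ref{thm:criterion}]\label{thm:C}
Let $m\ge1$. A spectrum is finitely built from $\BPn{m}$ if and only if it
underlies a complete $\fil_\ev^\star\bS$-module $X^\star$ such that
$\gr^wX=0$ for $w\ll0$ and
\[
\pi_*\bigl(\gr^*X/(p,v_1,\dots,v_m)\bigr)
\]
is finite. If the weights occurring in this group differ by less than
$p^{m+1}-1$, then there is a resolution with one copy of $\BPn{m}$ for each
basis element.
\end{thmx}

The closest precedent for the proof is the theorem of
Angeltveit--Lind~\cite{AL17} that $\BPn{m}$ is determined by its
cohomology, which corresponds to the case of one basis element. Their
argument, and its refinement by Lee~\cite{Lee}, rests on the vanishing of
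odd classes in a range of the Adams spectral sequence for self-maps of
$\BPn{m}$. We prove the vanishing statement that we need, with a sharp
bound and at all primes, in Theorem~\ref{thm:vanishing}, by means of
Buchsbaum--Rim complexes. The bound is $p^{m+1}-1$, while the weights in
the syntomic cohomology of $\BPn{m-1}$ range from $0$ to
$p+\dots+p^m\le p^{m+1}-2$. The other main step is a degeneration of
$\gr^*X$ to a direct sum of copies of $\BPn{m}$.

\medskip
\noindent{\bf Organization.}
In Section~\ref{sec:motivic} we set up motivic filtrations and relate
operations on $\BPn{m}$ to a Koszul complex. In Section~\ref{sec:vanishing}
we prove the vanishing theorem for that complex. In
Section~\ref{sec:degeneration} we construct the degeneration, and in
Section~\ref{sec:resolutions} we combine the two to prove
Theorem~\ref{thm:C}. Section~\ref{sec:tc} contains the applications. Only
there do we use the syntomic calculations of \cite{AKAR} and~\cite{AK26}.

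\medskip
\noindent{\bf Conventions.}
Spectra, tensor products and colimits are implicitly $p$-completed, as are
the functors $\K$, $\TC$, $\TC^-$ and $\TP$. The exception is the argument
of $\K(-)$, where completion is written explicitly. Filtrations are
decreasing and indexed by the integers, and a filtration is \emph{complete}
if its limit is zero. We write $\map$ for mapping spectra. We use Araki's
generators $v_i\in\BP_*$, with $v_0=p$. The \emph{weight} $\wt$ of an
element of $\BP_*\BP$ is half its degree. We fix $m\ge1$ and put
\[
I=(v_0,\dots,v_m)\,,\qquad
\sigma=\sum_{i=1}^m(p^i-1)\,,\qquad
\omega=p^{m+1}-1\,.
\]
Note that $p^m-1\le\sigma<\omega$.

\section{Motivic filtrations}\label{sec:motivic}

Let $\bS^\star=\fil_\ev^\star\bS$, let $\olS=\gr_\ev^*\bS$, and let $\cD$
be the $\infty$-category of $\olS$-modules in graded spectra. We define
twists by $M(w)^*=\Sigma^{2w}M^{*-w}$, and likewise for filtered objects.
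For $M,M'\in\cD$ we put
\[
\Ext^s(M,M')_w=[M(w),\Sigma^sM']
\quad\text{and}\quad
H^s(M)_w=\Ext^s(\olS,M)_w=\pi_{2w-s}M^w\,.
\]
A class $x\in H^s(M)_w$ has \emph{motivic filtration} $s(x)=s$,
\emph{weight} $w(x)=w$ and \emph{stem} $|x|=2w-s$. The algebra $\olS$ is
concentrated in weights $\ge0$, with $\olS^0=H\bZ_p$.

By \cite{GIKR22} and \cite[Theorem~1.13, Remark~4.15]{GWX21}, the symmetric
monoidal $\infty$-category $\cD$ is the $p$-completion of Hovey's stable
category of even $\BP_*\BP$-comodules. In particular, comodule algebras
give $\bE_\infty$ algebras in~$\cD$, and short exact sequences of comodules
give cofiber sequences. Square-zero extensions of comodule algebras give
square-zero extensions in~$\cD$, by \cite[Theorem~7.4.1.26]{Lur17}.

\begin{construction}\label{con:V}
Let $V_r$ and $J_r$ be the objects of $\cD$ that correspond to the
comodules $\BP_*/I^r$ and $I^r/I^{r+1}$, and let $V=V_1$. Then
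$V_{r+1}\to V_r$ is a square-zero extension by~$J_r$ for $r\ge1$. Since $I$
is generated by a regular sequence, $J_r$ has a finite filtration by
$V$-modules, with one quotient $V(\wt v^a)$ for each monomial $v^a$ of
degree~$r$ in $v_0,\dots,v_m$.

The object $V$ is obtained from $\olS$ by coning off $p,v_1,\dots,v_m$ in
turn, so $V\otimes M=M/(p,v_1,\dots,v_m)$. This is a finite extension of
$M/p$ and of suspensions of twists $(M/p)(w)$ with $0<w\le\sigma$.
\end{construction}

We say that $M\in\cD$ is \emph{$I$-complete} if $M\to\lim_rV_r\otimes M$ is
an equivalence. Since each $V_r$ is dualizable, the $I$-complete objects
form a stable subcategory that is closed under limits.

\begin{lemma}\label{lem:complete}
If the weights of $M$ are bounded below, then $M$ is $I$-complete. If $M$
is $I$-complete and $V\otimes M$ is concentrated in weights $\ge c$, then
so is~$M$. In particular, an $I$-complete $M$ with $V\otimes M=0$ is zero.
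\end{lemma}

\begin{proof}
For the first claim, only finitely many weights of $M$ contribute to any
given weight of the tower $\{V_r\otimes M\}$. So we may assume that $M$ is
concentrated in one weight, and then
\[
V_r\otimes M\simeq(\BP_*/I^r\otimes^L_{\BP_*}\bZ_p)\otimes_{\bZ_p}M\,.
\]
The tower $\{\BP_*/I^r\}$ is pro-equivalent to the tower of Koszul
complexes on $(v_0^r,\dots,v_m^r)$, and $v_1,\dots,v_m$ act by zero
on~$\bZ_p$. Hence $\{V_r\otimes M\}$ is pro-equivalent to $\{M/p^r\}$,
whose limit is~$M$. For the second claim, each $V_r\otimes M$ is an
extension of non-negative twists of $V\otimes M$.
\end{proof}

\begin{definition}\label{def:finite}
An object $Y\in\cD$ is \emph{$m$-finite} if its weights are bounded below
and the bigraded $\bF_p$-vector space $H^*(V\otimes Y)_*$ is finite. We
then choose a bihomogeneous basis for this vector space, and call its
elements the \emph{generators} of~$Y$. We say that $Y$ is \emph{narrow} if,
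in addition, all generators $x$ and $y$ satisfy
\begin{equation}\label{eq:narrow}
s(y)\le s(x)\quad\Longrightarrow\quad w(y)-w(x)<\omega\,.
\end{equation}
An $\bS^\star$-module $X^\star$ is $m$-finite, or narrow, if it is complete
and $\gr^*X$ has the corresponding property. Its \emph{underlying spectrum}
is $X=X^w$ for $w\ll0$.
\end{definition}

\begin{construction}\label{con:B}
Let $B=\BPn{m}$ be the quotient $\MU$-module with homotopy
$B_*=\BP_*/(v_j\mid j>m)=\bZ_p[v_1,\dots,v_m]$. Then
$B^\star=\tau_{\ge2\star}B$ is a module over
$\tau_{\ge2\star}\MU=\fil_\ev^\star\MU$, hence over~$\bS^\star$. Its
associated graded $\olB$ is the commutative ring $B_*$, placed in motivic
filtration~$0$. Moreover, $\olH=V\otimes\olB$ is $H\bF_p$, placed in
weight~$0$. For a generator $x$ we write
\[
B_x^\star=\Sigma^{-s(x)}B^\star(w(x))\,,\quad
\olB_x=\gr^*B_x\quad\text{and}\quad\olH_x=V\otimes\olB_x\,.
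\]
The underlying spectrum of $B_x^\star$ is $\Sigma^{|x|}B$.
\end{construction}

\begin{definition}\label{def:koszul}
Let $S=\bF_p[v_0,\dots,v_m]$ and $S[t]=S[t_1,t_2,\dots]$, with
$\wt v_i=\wt t_i=p^i-1$. Let $\cK=S[t]\otimes\Lambda(\tau_j\mid j>m)$ be
the Koszul complex with
\[
d\tau_j=f_j:=\sum_{i=0}^mv_i\,t_{j-i}^{p^i}\,.
\]
Here $\tau_j$ has homological degree~$1$ and weight $p^j-1$. Let
$\cK^\vee=\Hom_S(\cK,S)$ be the dual cochain complex. It is graded by
weight and by polynomial degree in the~$v_i$, and it is finite when both
are fixed.
\end{definition}

\begin{lemma}\label{lem:operations}
\leavevmode
\begin{enumerate}
\item[(a)] The spectral sequence obtained by applying $\Ext^*(\olB,-)_*$ to
the tower $\{V_r\otimes\olB\}$ has $(E_1,d_1)=\cK^\vee$.
\item[(b)] If there is a nonzero $V$-module map
$\olH\to\Sigma^q\olH(\delta)$, then $q\ge0$ and
$\delta\ge\sum_{i=1}^q(p^{m+i}-1)$.
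\end{enumerate}
\end{lemma}

\begin{proof}
The $\olB$-module $\olB\otimes\olB$ is
$B_*\otimes^L_{\BP_*}\BP_*\BP\otimes^L_{\BP_*}B_*$. This is the Koszul
complex of $B_*[t_1,t_2,\dots]$ on the images of $\eta_R(v_j)$ for $j>m$.
By \cite[Theorem~A2.2.5]{Rav86} these images are congruent to $f_j$
modulo~$I^2$. Now $V_r\otimes\olB=B_*/I^r$, the $I$-adic associated graded
of $B_*$ is~$S$, and
\[
\map(\olB,B_*/I^r)\simeq\map_{\olB}(\olB\otimes\olB,B_*/I^r)\,.
\]
This proves~(a). The case $r=1$ shows that the $V$-linear operations on
$\olH=V\otimes\olB$ are dual to
$\bF_p[t_1,t_2,\dots]\otimes\Lambda(\tau_j\mid j>m)$, which implies~(b).
\end{proof}

\section{Vanishing}\label{sec:vanishing}

\begin{theorem}\label{thm:vanishing}
For $q\ge1$, the group $H^q(\cK^\vee)$ is concentrated in weights
$\le-\omega$.
\end{theorem}

The bound is attained by the class dual to $\tau_{m+1}$. The proof takes up
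the rest of this section. We use a further grading, the \emph{length}, in
which $t_j$ and $\tau_j$ have length~$p^j$ and the $v_i$ have length~$0$.
This is the usual Brown--Gitler grading. It splits $\cK$ as a sum of
bounded complexes $\cK_l$ of finitely generated free $S$-modules.

Let $U$ be the complement of the origin in $\Spec S$. All sheaves on~$U$
will be graded by weight, and we use the same symbol for an $S$-module and
its sheaf. The only higher cohomology group of $\cO_U$ is $H^m(U,\cO_U)$.
It equals the only local cohomology group of~$S$ at the origin, and is
spanned by the Laurent monomials in which every $v_i$ has negative
exponent. So it is concentrated in weights $\le-\sigma$.

For a vector bundle $\cE$, let $T(\cE)=\bigoplus_jT^j(\cE)$ be the quotient
of $\Sym(\cE)$ by the $p$-th powers of the local sections of~$\cE$. We have
$T(\cE\oplus\cE')\cong T(\cE)\otimes T(\cE')$.

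\begin{definition}
A vector bundle on~$U$ is \emph{$D$-positive} if it has a left resolution
by finitely generated free modules whose generators have weights $\le-D$.
\end{definition}

\begin{lemma}\label{lem:positive}
Let $\cE$ be $D$-positive and let $\cE'$ be $D'$-positive. Then
$\cE\otimes\cE'$ is $(D+D')$-positive, and $T^j(\cE^\vee)^\vee$ is
$jD$-positive. For $q\ge1$, the group $H^q(U,\cE)$ is concentrated in
weights $\le-D-\sigma$.
\end{lemma}

\begin{proof}
For the first claim, tensor the resolutions. For the second, convert a
resolution of $\cE$ to a simplicial one, as in~\cite{DP61}. Its
augmentation is locally a simplicial homotopy equivalence, so it remains a
resolution after applying the functor $T^j((-)^\vee)^\vee$ in each degree.
This functor takes a free module generated in weights $\le-D$ to one
generated in weights $\le-jD$. For the last claim, let $F_\bullet\to\cE$ be
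a resolution. The spectral sequence
$H^a(U,F_b)\Rightarrow H^{a-b}(U,\cE)$ converges, since $U$ has finite
cohomological dimension. Only terms with $a\ge1$ contribute in positive
degrees.
\end{proof}

For $e\ge1$, let $L_e$ be the free $S$-module on the elements
$t_{e-i}^{p^i}$ with $0\le i<e$. Let $L'_e$ be the free $S$-module on the
elements $f_{e-a}^{p^a}$ with $0\le a<e-m$. All of these have length~$p^e$.
The formula
\[
f_{e-a}^{p^a}=\sum_{i=0}^mv_i^{p^a}\,t_{e-a-i}^{p^{a+i}}
\]
defines a map $L'_e\to L_e$. At a point of $U$ whose first nonzero
coordinate is~$v_h$, its matrix is in echelon form with pivots $v_h^{p^a}$.
Hence the map is locally split injective on~$U$, and its cokernel $\cN_e$
is a vector bundle.

\begin{lemma}\label{lem:PBW}
On $U$, the complex $\cK_l$ is a resolution of a vector bundle $\cV_l$.
This bundle has a finite filtration whose quotients are the bundles
$\bigotimes_eT^{j_e}(\cN_e)$ with $\sum_ej_ep^e=l$.
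\end{lemma}

\begin{proof}
Filter $S[t]$ by giving a monomial in the $t_j$ the sum of the base~$p$
digits of its exponents. This increasing filtration is multiplicative, and
its associated graded is $T(L)$, where $L=\bigoplus_eL_e$. Filter the
polynomial ring $S[f]=S[f_j\mid j>m]$ in the same way. The map
$S[f]\to S[t]$ preserves the filtrations and induces $T(L')\to T(L)$, where
$L'=\bigoplus_eL'_e$.

Put $\cN=\bigoplus_e\cN_e$. Locally on $U$ we have
$T(L)\cong T(L')\otimes T(\cN)$. Lifts of a local basis of $T(\cN)$
therefore form a basis of $S[t]$ as a filtered $S[f]$-module. It follows
that the Koszul complex resolves $S[t]/(f_j\mid j>m)$ on~$U$, and that the
induced filtration of this quotient has associated graded
$T(\cN)=\bigotimes_eT(\cN_e)$. Now take the part of length~$l$.
\end{proof}

\begin{proposition}\label{prop:BR}
For $e\le m$ the bundle $\cN_e^\vee$ is $(p^e-p^{e-1})$-positive. For $e>m$
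it is $(\omega-\sigma)$-positive.
\end{proposition}

\begin{proof}
Let $F=L_e^\vee$. Its generators have weights $p^i-p^e$ for $0\le i<e$. If
$e\le m$, then $\cN_e^\vee=F$ and the claim is clear.

Otherwise, let $r=e-m$ and $G=(L'_e)^\vee$. The generators of $G$ have
weights $p^a-p^e$ for $0\le a<r$. On~$U$ the map $F\to G$ is surjective,
with kernel $\cN_e^\vee$. Its Buchsbaum--Rim complex is therefore exact
on~$U$, see \cite[\S A2.6]{Eis95}. This gives a resolution
\[
0\to C_{m-1}\to\dots\to C_0\to\cN_e^\vee\to0\,,\qquad
C_j=\Lambda^{r+1+j}F\otimes(\Sym^jG)^\vee\otimes(\Lambda^rG)^\vee\,.
\]
The largest weight of a generator of $C_j$ is
\[
\sum_{i=m-1-j}^{e-1}(p^i-p^e)+j(p^e-1)+\sum_{a=0}^{r-1}(p^e-p^a)
=-p^e+\sum_{i=m-1-j}^{e-1}p^i-\sum_{a=0}^{r-1}p^a-j\,.
\]
This is a nondecreasing function of $j$. Its value at $j=m-1$ is $-D$,
where
\[
D=p^r\bigl(p^m-(1+p+\dots+p^{m-1})\bigr)+m-1\,.
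\]
The factor multiplying $p^r$ is positive and $r\ge1$, so
\[
D\ge p^{m+1}-(p+\dots+p^m)+m-1=\omega-\sigma\,.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:vanishing}]
We treat each $\cK_l^\vee$ separately. If $l<p^{m+1}$ then $\cK_l$ is
concentrated in degree~$0$, so assume that $l\ge p^{m+1}$. Then
\begin{equation}\label{eq:length}
(1-1/p)\,l\ge p^{m+1}-p^m\ge\omega-\sigma\,.
\end{equation}
By Lemma~\ref{lem:PBW} there is a fiber sequence
\[
R\Gamma_{\{0\}}(\cK_l^\vee)\longrightarrow\cK_l^\vee\longrightarrow
R\Gamma(U,\cV_l^\vee)\,,
\]
where the first term is local cohomology at the origin. Each $S$-module
generator of $\cK_l$ has weight $\ge(1-1/p)l$. By~\eqref{eq:length}, the
cohomology of the first term is therefore concentrated in weights
$\le-(\omega-\sigma)-\sigma=-\omega$.

The bundle $\cV_l^\vee$ is a finite extension of bundles
$\bigotimes_eT^{j_e}(\cN_e)^\vee$ with $\sum_ej_ep^e=l$. Each of these is
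$(\omega-\sigma)$-positive. If $j_e>0$ for some $e>m$, this follows
directly from Lemma~\ref{lem:positive} and Proposition~\ref{prop:BR}.
Otherwise the same results show that the bundle is $(1-1/p)l$-positive, and
we use~\eqref{eq:length}. By Lemma~\ref{lem:positive},
$H^q(U,\cV_l^\vee)$ is concentrated in weights $\le-\omega$ for $q\ge1$.
The theorem follows from the long exact sequence.
\end{proof}

\section{Degeneration}\label{sec:degeneration}

We would like to calculate $\Ext^*(\olB,Y)_*$, for narrow~$Y$, by a
spectral sequence that starts with one copy of $H^*(\cK^\vee)$ for each
generator. The $I$-adic filtration of $Y$ does not achieve this, because
the $k$-invariants of $V\otimes Y$ give differentials that come before the
Koszul differential. We shall reindex that filtration so as to postpone
them.

\begin{notation}\label{not:filtered}
In this section we use filtered objects of~$\cD$, and write $\lambda$ for
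their structure maps. For $M\in\cD$, let $M\{a\}$ be the filtered object
that is $M$ in filtrations $\le a$ and zero otherwise. For a filtered
object $\wtl M$, we write $\wtl M^{-\infty}$ for its colimit and
$\wtl M/\lambda^k$ for the filtered object $a\mapsto\wtl M^a/\wtl M^{a+k}$.
We regard the latter as a module over the $\bE_\infty$ algebra
$\bZ_p[\lambda]/\lambda^k$, so that both constructions are symmetric
monoidal.

Fix a narrow $Y\in\cD$. After a twist, we may choose $N$ so that all
generators have weights in $[0,N-1]$. Put
\[
\phi(x)=2N\,s(x)+w(x)\,.
\]
Let $\wtl V_r$ be the algebra $V_r$, filtered so that $I^j/I^r$ lies in
filtration $Nj$. Thus $\wtl V_1=V\{0\}$, and $\wtl V_{r+1}\to\wtl V_r$ is a
square-zero extension by $J_r\{Nr\}$. Finally, let
\[
Z=\bigoplus_x\olB_x\{\phi(x)\}\,,
\]
where $x$ runs through the generators of~$Y$.
\end{notation}

\begin{lemma}\label{lem:modI}
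There is a $\wtl V_1$-module $\wtl Y_1$, which is a finite extension of the
objects $\olH_x\{\phi(x)\}$, with equivalences
\[
\wtl Y_1^{-\infty}\simeq V\otimes Y
\qquad\text{and}\qquad
\wtl Y_1/\lambda^{N+1}\simeq(\wtl V_1\otimes Z)/\lambda^{N+1}\,.
\]
The copy of $\olH_x$ carries the generator~$x$.
\end{lemma}

\begin{proof}
Let $M=V\otimes Y$. A $V$-module that is concentrated in one weight is a
sum of suspensions of a twist of~$\olH$. So the filtration of $M$ by weight
has the $\olH_y$ as its layers. Let $x$ be a generator for which $s(x)$ is
maximal. The obstructions to lifting the inclusion of $\olH_x$ in its layer
to a $V$-module map $\olH_x\to M$ are maps $\olH_x\to\Sigma\olH_y$. These
have degree $q=1+s(x)-s(y)\ge1$, and $w(y)-w(x)<\omega$
by~\eqref{eq:narrow}. They vanish by Lemma~\ref{lem:operations}(b). Taking
the cofiber of the sum of the lifts, and repeating, we obtain a resolution
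$\dots\to M_{s+1}\to M_s\to\cdots$ of $M$ with layers
$\bigoplus_{s(x)=s}\olH_x$.

We lift $M_s$ to a filtered object $\wtl M_s$ by descending induction
on~$s$. The object $\wtl M_{s+1}$ is constant in filtrations $\le2N(s+1)$,
and $\phi(x)+N+1\le2N(s+1)$ when $s(x)=s$. Hence each attaching map
$\Sigma^{-1}\olH_x\to M_{s+1}$ lifts to a filtered map
$\Sigma^{-1}\olH_x\{\phi(x)\}\to\wtl M_{s+1}$ that is divisible by
$\lambda^{N+1}$. Let $\wtl M_s$ be the cofiber of the sum of these lifts.
They are null modulo $\lambda^{N+1}$, which gives the splitting. We take
$\wtl Y_1$ to be the last of the $\wtl M_s$.
\end{proof}

We use the following form of square-zero obstruction theory,
see~\cite{Bar}. Let $A'\to A$ be a square-zero extension by~$J$ in a
presentably symmetric monoidal stable $\infty$-category. Each $A$-module
$M$ has an obstruction map $M\to\Sigma^2J\otimes_AM$, and the space of
lifts of $M$ to an $A'$-module is equivalent to the space of
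nullhomotopies of that map. This description is compatible with
colimit-preserving symmetric monoidal functors.

\begin{proposition}\label{prop:degeneration}
There is a complete filtered object $\wtl Y$, constant with value~$Y$ in
low filtrations, with an equivalence
\[
\wtl Y/\lambda^{N+1}\simeq\lim_r\,(\wtl V_r\otimes Z)/\lambda^{N+1}
\]
and a map $\wtl Y\to\wtl Y_1$ that is compatible with these identifications
and those of Lemma~\ref{lem:modI}.
\end{proposition}

\begin{proof}
We construct $\wtl V_r$-modules $\wtl Y_r$ for $r\ge1$, with equivalences
\begin{equation}\label{eq:two}
\wtl Y_r^{-\infty}\simeq V_r\otimes Y
\qquad\text{and}\qquad
\wtl Y_r/\lambda^{N+1}\simeq(\wtl V_r\otimes Z)/\lambda^{N+1}\,,
\end{equation}
such that the data for $r+1$ reduce to the data for~$r$. The case $r=1$ is
Lemma~\ref{lem:modI}.

Given the data for $r$, let $F^\star$ be the filtered spectrum of
$\wtl V_r$-module maps from $\wtl Y_r$ to
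$J_r\{Nr\}\otimes_{\wtl V_r}\wtl Y_r$. By adjunction, it is also the
filtered spectrum of $\wtl V_1$-module maps
\[
\wtl Y_1\longrightarrow J_r\{Nr\}\otimes_{\wtl V_1}\wtl Y_1\,.
\]
By Construction~\ref{con:V} and Lemma~\ref{lem:modI}, it is a finite
extension of the filtered spectra
\begin{equation}\label{eq:layer}
\map_V\bigl(\olH_x,\olH_y(\wt v^a)\bigr)\{\Delta\}\,,\qquad
\Delta=Nr+\phi(y)-\phi(x)\,,
\end{equation}
where $x$ and $y$ are generators and $v^a$ is a monomial of degree~$r$. The
same description shows that the analogous mapping spectra for the two
modules in~\eqref{eq:two} are $F^{-\infty}$ and $F^0/F^{N+1}$.

The obstruction to lifting $\wtl Y_r$ is a point of
$\Omega^\infty\Sigma^2F^0$. The lifts $V_{r+1}\otimes Y$ and
$(\wtl V_{r+1}\otimes Z)/\lambda^{N+1}$ provide nullhomotopies of its
images for $F^{-\infty}$ and $F^0/F^{N+1}$, and we need one nullhomotopy
that induces both. The fiber of $F^0\to F^{-\infty}\oplus F^0/F^{N+1}$ is
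$\Sigma^{-1}F^{-\infty}/F^{N+1}$. So it suffices to prove that
$\pi_{-1}(F^{-\infty}/F^{N+1})=0$. For this we check that $\Delta>N$
whenever the mapping spectrum in~\eqref{eq:layer} has nonzero $\pi_{-1}$.

Put $q=1+s(x)-s(y)$ and $d=w(y)-w(x)$. Then $d>-N$ and
\[
\Delta=N(r+2-2q)+d\,.
\]
Since $\wt v^a\le r(p^m-1)$, Lemma~\ref{lem:operations}(b) gives $q\ge0$
and
\begin{equation}\label{eq:estimate}
d+r(p^m-1)\ge\sum_{i=1}^q(p^{m+i}-1)\,.
\end{equation}
If $q=0$, or if $q=1$ and $r\ge2$, then $\Delta\ge2N+d>N$. If $q=r=1$, then
\eqref{eq:estimate} gives $d>0$, so $\Delta=N+d>N$. If $q\ge2$, then
$d<\omega$ by~\eqref{eq:narrow}, and \eqref{eq:estimate} gives
\[
r(p^m-1)>(q-1)(p^{m+2}-1)\ge4(q-1)(p^m-1)\,.
\]
Hence $r+2-2q\ge2$, and again $\Delta>N$. This completes the induction.

Let $\wtl Y=\lim_r\wtl Y_r$. Each $\wtl Y_r$ is an extension of the objects
$J_j\{Nj\}\otimes_{\wtl V_1}\wtl Y_1$ for $0\le j<r$. So it is zero in high
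filtrations and constant in filtrations $\le\min_x\phi(x)$. It follows that
$\wtl Y$ is complete, and constant in the same range with value
$\lim_rV_r\otimes Y$. This is $Y$, by Lemma~\ref{lem:complete}. The
remaining claims follow by passing to the limit in~\eqref{eq:two}.
\end{proof}

\section{Resolutions}\label{sec:resolutions}

\begin{proposition}\label{prop:top}
Let $Y\in\cD$ be narrow, and let $x$ be a generator for which $s(x)$ is
maximal.
\begin{enumerate}
\item[(a)] $\Ext^s(\olB,Y)_w=0$ for $s>s(x)$ and $w\ge w(x)$.
\item[(b)] There is a map $\olB_x\to Y$ that sends the generator
of $\olB_x$ to~$x$.
\end{enumerate}
\end{proposition}

\begin{proof}
For each $w$, consider the spectral sequence of the complete filtered
spectrum $G^\star=\map(\olB(w),\wtl Y^\star)$. Its $E_{N+1}$-term in
filtration~$a$ is the image of
\[
\pi_*(G^a/G^{a+N+1})\longrightarrow\pi_*(G^{a-N}/G^{a+1})\,,
\]
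so it only depends on $\wtl Y/\lambda^{N+1}$. By
Proposition~\ref{prop:degeneration} we may calculate it with
$\lim_r\wtl V_r\otimes Z$ in place of~$\wtl Y$. That object is a sum of
copies of $\olB$ with their $I$-adic filtrations, stretched by the
factor~$N$. By Lemma~\ref{lem:operations}(a), the part of $E_{N+1}$ that
contributes to $\Ext^s(\olB,Y)_w$ is
\[
\bigoplus_yH^{s-s(y)}(\cK^\vee)_{w-w(y)}\,.
\]
Here a class of polynomial degree $r$ in the summand for~$y$ has filtration
$\phi(y)+Nr$. These groups are finite in each filtration, so the spectral
sequence converges strongly.

Let $s>s(x)$ and $w\ge w(x)$. For every $y$ we have $s-s(y)\ge1$, and
$w-w(y)>-\omega$ by~\eqref{eq:narrow}. So the displayed group vanishes by
Theorem~\ref{thm:vanishing}. This proves~(a).

The same vanishing shows that the class of the identity of $\olB$, in the
summand for~$x$, is an infinite cycle. It is represented by a map
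$\olB_x\to\wtl Y^{\phi(x)}\to Y$. Comparing with $\wtl Y_1$, we see that
this map sends the generator of $\olB_x$ to $x$ plus a linear combination
of generators $y$ in the same bidegree with $\phi(y)>\phi(x)$. There are no
such~$y$, since $\phi$ only depends on the bidegree. This proves~(b).
\end{proof}

\begin{theorem}\label{thm:narrow}
Every narrow $\bS^\star$-module $X^\star$ has a resolution by
$\bS^\star$-modules, with layers
\[
\bigoplus_{s(x)=s}B_x^\star\,,
\]
in which the copy of $B_x^\star$ carries the generator~$x$. Hence its
underlying spectrum has a resolution with layers
$F^s=\bigoplus_{s(x)=s}\Sigma^{|x|}\BPn{m}$.
\end{theorem}

\begin{proof}
Let $Y=\gr^*X$. If there are no generators, then $Y=0$ by
Lemma~\ref{lem:complete}, and $X^\star=0$ by completeness.

Otherwise, let $x$ be a generator for which $s(x)$ is maximal, and choose
$\olB_x\to Y$ as in Proposition~\ref{prop:top}(b). The filtered spectrum of
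$\bS^\star$-module maps from $B_x^\star$ to $X^\star$ is complete, and its
associated graded is the graded spectrum of $\olS$-module maps from
$\olB_x$ to~$Y$. The obstructions to lifting our map to
$B_x^\star\to X^\star$ therefore lie in stem $|x|-1$ and weights $w(x)+j$
for $j\ge1$, that is, in the groups
\[
\Ext^{s(x)+1+2j}(\olB,Y)_{w(x)+j}\,.
\]
They vanish by Proposition~\ref{prop:top}(a).

Take the sum of these lifts over all generators of maximal motivic
filtration. Its cofiber is complete, has weights bounded below, and has as
its generators the remaining generators of $X^\star$. So it is narrow, and
we conclude by induction.
\end{proof}

\begin{theorem}\label{thm:criterion}
A spectrum is finitely built from $\BPn{m}$ if and only if it underlies an
$m$-finite $\bS^\star$-module.
\end{theorem}

\begin{proof}
Let $X^\star$ be $m$-finite, and let $Y=\gr^*X$. By
Construction~\ref{con:V}, $(V\otimes Y)^w$ is a finite extension of $Y^w/p$
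and of suspensions of $Y^{w'}/p$ for $w'<w$. By induction on~$w$, each
$\pi_*(Y^w/p)$ is finite. So each $Y^w$ is a perfect $H\bZ_p$-module. Since
$H\bZ_p=B/(v_1,\dots,v_m)$, it follows that $X/X^a$ is finitely built
from~$B$ for every~$a$.

Choose $a$ larger than the weight of every generator, and let
$W^\star=X^{\max(\star,a)}$. This construction is right adjoint to the
inclusion of the filtered spectra that are constant in filtrations $\le a$.
Those are closed under tensoring with $\bS^\star$, so $W^\star$ is an
$\bS^\star$-module. It is complete, and $\gr^*W$ is the part $Y^{\ge a}$
of~$Y$ in weights $\ge a$. In the cofiber sequence
\[
V\otimes Y^{\ge a}\longrightarrow V\otimes Y\longrightarrow V\otimes Y^{<a}
\]
the last two terms have finite homotopy, concentrated in weights
$<a+\sigma$. Hence $W^\star$ is $m$-finite, and its generators have weights
in $[a,a+\sigma-1]$. Since $\sigma<\omega$, it is narrow. By
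Theorem~\ref{thm:narrow} its underlying spectrum $X^a$ is finitely built
from~$B$, and therefore so is~$X$.

For the converse, consider the finite extensions of suspensions and twists
of~$B^\star$. These are $m$-finite, so it suffices to prove that their
underlying spectra are closed under cofibers. This will follow if, for any
two such modules $X^\star$ and~$W^\star$, the map
\[
\map_{\bS^\star}(X^\star,W^{\star-j})\longrightarrow\map(X,W)
\]
is an isomorphism on any given homotopy group for $j\gg0$. We may assume
that $X^\star=W^\star=B^\star$. The cofiber of the map is then
$\map_{\bS^\star}(B^\star,\tau_{<2(\star-j)}B)$. The module
$\fil_\ev^\star\MU$ is built from cells $\bS^\star(w)$, and $B^\star$ is
obtained from it by coning off a regular sequence. So $B^\star$ is built
from cells $\Sigma^q\bS^\star(w)$ with $q\ge0$. Such a cell contributes
$\Sigma^{-2w-q}\tau_{<2(w-j)}B$ to the cofiber, which is therefore
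concentrated in degrees $<-2j$.
\end{proof}

\section{Topological cyclic homology and algebraic $K$-theory}\label{sec:tc}

In this section $R$ is either a connective $\bE_\infty$-ring that is
chromatically $p$-quasi-lci in the sense of~\cite{HRW}, or an $\bE_1$
$\MU$-algebra form of $\BPn{n}$. In the second case we use the $\MU$-based
motivic filtration, as in \cite{AKHW,AK26}. The first case includes $\ko$,
by \cite[\S2]{AKAR}.

We recall the following from these references. The filtration
$\fil_\mot^\star\TC(R)$ is a complete and exhaustive $\bS^\star$-module,
and is the fiber of
\[
\mathrm{can}-\varphi\colon\fil_\mot^\star\TC^-(R)\longrightarrow
\fil_\mot^\star\TP(R)\,.
\]
The source and target are the totalizations of
$\tau_{\ge2\star}((M^\bullet)^{h\bT})$ and
$\tau_{\ge2\star}((M^\bullet)^{t\bT})$, where $M^\bullet$ is a cosimplicial
connective even spectrum with circle action. The syntomic cohomology modulo
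$(p,v_1,\dots,v_m)$ of $R$ is $H^*(V\otimes\gr_\mot^*\TC(R))_*$.

\begin{theorem}\label{thm:general}
Let $C$ be a nonzero finite spectrum with even cells, and put
\[
X^\star=\fil_\ev^\star C\otimes_{\bS^\star}\fil_\mot^\star\TC(R)\,.
\]
Suppose that $H^*(V\otimes\gr^*X)_*$ is finite. Then $X^\star$ is
$m$-finite. Hence $C\otimes\TC(R)$ is finitely built from $\BPn{m}$, and
$\TC(R)$ lies in the thick subcategory generated by $\BPn{m}$.
\end{theorem}

\begin{proof}
The module $X^\star$ is complete, because $\fil_\ev^\star C$ is a finite
cell $\bS^\star$-module. We need to bound its weights from below.

For a connective even spectrum $M$ with circle action, the homotopy fixed
point and Tate spectral sequences collapse. So $\pi_{2w}M^{h\bT}$ is the
limit of the surjective tower of groups $\pi_{2w}F(S^{2k+1}_+,M)^{\bT}$,
whose $k$-th term is zero for $w<-k$. Also,
$\pi_{2w}M^{h\bT}\to\pi_{2w}M^{t\bT}$ is an isomorphism for $w\le0$. It
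follows that $\gr_\mot^*\TC^-(R)$ is a limit of objects whose weights are
bounded below, and that the cofiber of $\mathrm{can}$ is concentrated in
positive weights. By Lemma~\ref{lem:complete}, $\gr_\mot^*\TC^-(R)$ and
$\gr_\mot^*\TP(R)$ are $I$-complete, and hence so is $\gr^*X$. The same
lemma now shows that the weights of $\gr^*X$ are bounded below.

Thus $X^\star$ is $m$-finite, and Theorem~\ref{thm:criterion} applies. The
last claim follows because $C$ has type~$0$, so that $\bS$ lies in the
thick subcategory generated by~$C$, by~\cite{HS98}.
\end{proof}

For $\BPn{n}$ our input is the calculation by Angelini-Knoll~\cite{AK26},
which extends that of~\cite{HRW} for $n=1$. It says that the syntomic
cohomology modulo $(p,v_1,\dots,v_n)$ of any $\bE_1$ $\MU$-algebra form of
$\BPn{n}$ is the free $\bF_p[v_{n+1}]$-module on
\begin{equation}\label{eq:syntomic}
\Lambda(\partial,\lambda_1,\dots,\lambda_{n+1})\ \oplus\
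\bigoplus_{j=1}^{n+1}\Lambda(\lambda_i\mid 1\le i\le n+1,\ i\ne j)
\{\Xi_{j,d}\mid0<d<p\}\,.
\end{equation}
The classes $\partial$, $\lambda_j$ and $\Xi_{j,d}$ have motivic
filtration~$1$, and their weights are $0$, $p^j$ and $p^j-dp^{j-1}$,
respectively.

\begin{theorem}\label{thm:BPn}
Let $R$ be an $\bE_1$ $\MU$-algebra form of $\BPn{n}$, with $n\ge0$. Then
$\TC(R)$ has a resolution with layers
\[
F^s=\bigoplus_{s(x)=s}\Sigma^{|x|}\BPn{n+1}\,,\qquad0\le s\le n+2\,,
\]
where $x$ runs through the $2^{n+2}+2^n(n+1)(p-1)$ monomials
in~\eqref{eq:syntomic}. The spectrum $\K(R^\wedge_p)$ is finitely built
from $\BPn{n+1}$.
\end{theorem}

\begin{proof}
Take $m=n+1$. By Theorem~\ref{thm:general}, $\fil_\mot^\star\TC(R)$ is
$m$-finite, and its generators are the monomials in~\eqref{eq:syntomic}.
Their weights lie between $0$ and
\[
p+p^2+\dots+p^m=\frac{p^{m+1}-p}{p-1}\le p^{m+1}-2<\omega\,.
\]
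So the module is narrow, and Theorem~\ref{thm:narrow} gives the resolution.
By \cite{HM97} and~\cite{Dun97} there is a cofiber sequence
\[
\K(R^\wedge_p)\longrightarrow\TC(R)\longrightarrow\Sigma^{-1}H\bZ_p\,,
\]
whose third term is also finitely built from $\BPn{n+1}$.
\end{proof}

\begin{remark}
For $R=\ell$ and $p\ge5$, no resolution has fewer than $4p+4$ copies of
$\BPn{2}$. Indeed, the dimension of $V(1)_*(-)$ in degrees $\le k$ is
subadditive in cofiber sequences. By~\cite{AR02}, this dimension grows
$4p+4$ times as fast with $k$ for $\TC(\ell)$ as it does for $\BPn{2}$.
\end{remark}

We now take $p=2$ and $m=2$. The spectrum $\tmf_1(3)$ is a form of
$\BPn{2}$ by~\cite{LN14}, so it is equivalent to $\BPn{2}$ by~\cite{AL17}.
It is also the tensor product of $\tmf$ with a finite spectrum having eight
even cells, by~\cite{Mat16}. Hence $\tmf$, $\tmf_1(3)$ and $\BPn{2}$
generate the same thick subcategory.

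\begin{theorem}\label{thm:ko}
Let $p=2$. The spectrum $C\eta\otimes\TC(\ko)$ has a resolution with layers
$F^0,\dots,F^3$ as in Table~\ref{tab:ko}. The spectra $\TC(\ko)$,
$\K(\ko)$, $\K(\KO)$, $\K(\ku)$ and $\K(\KU)$ lie in the thick subcategory
generated by~$\tmf$.
\end{theorem}

\begin{proof}
Apply Theorem~\ref{thm:general} with $C=C\eta$. By
\cite[Theorem~B]{AKAR}, the syntomic cohomology modulo $(2,\eta,v_1)$ of
$\ko$ is a free $\bF_2[v_2]$-module of rank~$14$. Its basis gives the
generators of $X^\star$. Their stems are those in Table~\ref{tab:ko}, and
their names and weights are as follows.
\[
\begin{array}{cll}
\hline
s&\text{generators}&\text{weights}\\
\hline
0&1&0\\
1&\partial,\ \varsigma,\ \nu,\ w,\ \lambda'_1,\ \lambda_2&0,1,2,3,3,4\\
2&\varsigma\nu,\ \nu^2,\ \partial\lambda_2,\ \nu w,\ \nu\lambda_2,\
\lambda'_1\lambda_2&3,4,4,5,6,7\\
3&\nu^2w&7\\
\hline
\end{array}
\]
Here $\omega=7$. If $w(y)-w(x)\ge7$, then $x$ has weight~$0$ and $y$ has
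weight~$7$, so $s(x)\le1<s(y)$. Hence \eqref{eq:narrow} holds, and
Theorem~\ref{thm:narrow} gives the resolution.

Let $\mathcal T$ be the thick subcategory generated by $\tmf$. It contains
$\TC(\ko)$, by Theorem~\ref{thm:general}. It contains $\ku\simeq\BPn{2}/v_2$,
and also $\ko$, because $\ku\simeq C\eta\otimes\ko$ and $\eta$ is
nilpotent. By Theorem~\ref{thm:BPn} it contains $\TC(\bZ)$ and $\TC(\ku)$.
For each $A\in\{H\bZ,\ko,\ku\}$, the cofiber of $\K(A)\to\TC(A)$ is the
cofiber of a map $\Sigma^{-2}\ku\to\Sigma^4\ko$, by \cite{Dun97} and
\cite[Theorem~3.13]{Rog02}. So $\K(A)\in\mathcal T$. The periodic cases
follow from the localization sequences
\[
\K(\bZ)\to\K(\ku)\to\K(\KU)\qquad\text{and}\qquad
\K(\bZ)\to\K(\ko)\to\K(\KO)
\]
of \cite{BM08} and~\cite{BL}.
\end{proof}

\begin{corollary}\label{cor:unital}
Let $R$ be an $\bE_1$ $\MU$-algebra form of $\BPn{n}$. The unit
$\bS\to\BPn{n+1}$ factors through the unit $\bS\to\K(R)$, as a map of
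spectra. For $p=2$, the unit $\bS\to\tmf_1(3)$ factors through the unit
$\bS\to\K(\ko)$.
\end{corollary}

\begin{proof}
In both cases, the narrow module $X^\star$ used above has just one
generator in its lowest motivic filtration, namely the class of the unit
$\bS^\star\to X^\star$. Theorem~\ref{thm:narrow} gives a projection
$X^\star\to B^\star$ that is nonzero on this class. So the composite
$\bS\to X\to B$ is an element of $\pi_0B=\bZ_p$ that is nonzero modulo~$p$.
We can rescale the projection so that this element is~$1$. Finally, the map
$\bS\to X$ factors through algebraic $K$-theory, by the cyclotomic trace.
\end{proof}

\end{document}
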